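\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{rmk}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Constructing almost optimal coverings of the plane\\
by rotated pyjama stripes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The subject of this paper is the quantitative pyjama problem: how many rotations about the origin of the set $\{(x,y):\operatorname{dist}(x,\Z)\le\eps\}$ are needed to cover the plane? At least $1/(2\eps)$ are necessary, while the upper bound of Kravitz and Leng is triply exponential in a power of $1/\eps$. A covering by $\eps^{-1}\exp\big(O(\sqrt{\log(1/\eps)})\big)$ rotations is constructed. In particular, polynomially many rotations suffice, which answers a question of Green, and the optimal exponent is $1$. The rotations are drawn from boxes in multiplicative groups of unit vectors of number fields and from rotated copies of such boxes.
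\end{abstract}

\section{Introduction}

We study a covering problem posed by A.~Iosevich, M.~Kolountzakis and M.~Matolcsi \cite{IKM} and known as the pyjama problem. Identify the plane with $\C$, and let $\|x\|$ be the distance from $x\in\mathbb R$ to the nearest integer. For $0<\eps<1/2$ say that a set $A$ of unit vectors \emph{covers} a point $z$ if
\[
\|\re(az)\|\le\eps\quad\text{for some } a\in A .
\]
One vector covers a periodic family of parallel stripes. Denote by $N(\eps)$ the least size of a set which covers every point of the plane. A family of stripes has density $2\eps$, so
\[
N(\eps)\ge\frac1{2\eps}.
\]

Let us recall the upper estimates. R.~Malikiosis, M.~Matolcsi and I.~Ruzsa \cite{MMR} proved that $N(1/5)$ is finite and that no covering with $\eps<1/3$ is periodic. F.~Manners \cite{Manners} proved that $N(\eps)$ is finite for every $\eps$. His argument is modelled on Furstenberg's $\times2,\times3$ theorem and gives no bound. The determination of $N(\eps)$ is Problem~41 in the list of B.~Green \cite{Green}, who asks whether $\eps^{-C}$ rotations are enough. The best estimate known to us is due to N.~Kravitz and J.~Leng \cite{KL}:
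\[
N(\eps)\le\exp\exp\exp\big(\eps^{-O(1)}\big).
\]

Can the density bound be close to the truth? We show that it is. Theorem~\ref{main} below states that
\[
N(\eps)\le\eps^{-1}\exp\Big(C\sqrt{\log(1/\eps)}\Big)
\]
with an absolute constant $C$. The estimates are collected in Table~\ref{known}.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
$\eps$ & Estimate for $N(\eps)$ & Source\\
\hline
any & $\ge 1/(2\eps)$ & density\\
\hline
$\eps\ge1/5$ & finite & \cite{MMR}\\
\hline
any & finite & \cite{Manners}\\
\hline
small & $\le\exp\exp\exp(\eps^{-O(1)})$ & \cite{KL}\\
\hline
any & $\le\eps^{-1}\exp\big(C\sqrt{\log(1/\eps)}\big)$ & Theorem~\ref{main}\\
\hline
\end{tabular}
\caption{Lower and upper estimates for $N(\eps)$.}
\label{known}
\end{table}

Our construction shares its use of products of unit vectors with the scheme by which V.~Voronov, A.~Neopryatnaya and E.~Dergachev \cite{VND}, extending a construction of M.~Heule, obtained 5-chromatic unit distance graphs without the Moser spindle. They form all products of some unit vectors of a number field with bounded exponents, and attach to the resulting configuration a copy rotated by a solution $\psi$ of an equation $|z-\psi w|=1$. The essential freedom is the choice of the generators and of the field. Manners also uses products of unit vectors, with two fixed generators in $\Q(i)$, and the rotated copies of Section~\ref{gluing} are a version of his ``irrational trick''. Here the number of generators grows with $1/\eps$, the fields vary, and only a small random part of the products is retained.

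Several other known ideas enter Section~\ref{gauss}. The use of entropy goes back to B.~Host \cite{Host} and, in effective form, to J.~Bourgain, E.~Lindenstrauss, P.~Michel and A.~Venkatesh \cite{BLMV}, whose method underlies \cite{KL}. M.~Einsiedler and A.~Fish \cite{EF} observed that a large semigroup forces either positive entropy or rationality. The averaging over dilations is in the spirit of N.~Alon and Y.~Peres \cite{AP}. We use none of these theorems directly. Apart from elementary facts, the proof needs only the prime number theorem for primes $\equiv1\pmod4$ and Weil's bound for character sums.

\section{Boxes of unit vectors}

Throughout the proof $\eps$ is sufficiently small, all implied constants are absolute, and
\[
\OO=\Z[i],\qquad \lambda=\log(1/\eps),\qquad X=\lceil\exp(\lambda^6)\rceil .
\]
The \emph{box} generated by unit vectors $\phi_1,\dots,\phi_J$ consists of the products
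\[
\phi_1^{e_1}\cdots\phi_J^{e_J},\qquad e_j\in\{0,1\}.
\]
Its random element is obtained by choosing the exponents uniformly and independently. A box has up to $2^J$ elements, but the logarithm of their common denominator is only the sum of the logarithms for the generators. By the next statement, it is this logarithm that we pay for.

\begin{prop}\label{sample}
Let $d,N$ be positive integers and $0<\rho\le1$. Let $w=w'+w''\sqrt d$ be a random unit vector with $w',w''\in N^{-1}\OO$ and $|w'|,|w''|\le1$. There is a set of $O(\rho^{-1}\log(N/\eps))$ unit vectors which covers every $z$ such that
\begin{equation}\label{often}
\PP\big(\|\re(wz)\|\le\eps/2\big)\ge\rho .
\end{equation}
\end{prop}

\begin{proof}
Modulo $1$, the number $\re(wz)$ depends only on the point $(z,\sqrt d\,z)$ of $(\C/N\OO)^2$. Divide this torus into $M=(N\lceil8/\eps\rceil)^4$ products of squares of side at most $\eps/8$. If $z$ and $z_1$ belong to the same cell, then $\|\re(w(z-z_1))\|<\eps/2$. In each cell containing a point with property \eqref{often}, mark one such point. Take $s>\rho^{-1}\log M$ independent copies of $w$. The probability that some marked point $z_1$ has $\|\re(wz_1)\|>\eps/2$ for all the copies is at most $Me^{-\rho s}<1$.
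\end{proof}

Now let $d\equiv2\pmod4$ be positive, and put $R=\Z[\sqrt d]$. Write the elements of $\Q(i,\sqrt d)$ as $w=w'+w''\sqrt d$ with $w',w''\in\Q(i)$, and put $w^\sigma=w'-w''\sqrt d$. For odd $q$ define
\[
T(q)=\{w\in R[i]/qR[i]:\ w\bar w=1\}.
\]
The homomorphism $\alpha\mapsto\alpha/\bar\alpha$ maps the units of $R[i]/qR[i]$ onto $T(q)$. Indeed, the norms of $1+w$ and $i(1-w)$ add up to $4$, so over each local factor of $R/qR$ one of these elements is a unit, and it is a preimage of $w$.

We need one box which is equidistributed modulo all $q\le X^4$ at once. The argument is that of Erd\H os and R\'enyi \cite{ER}.

\begin{prop}\label{box}
Let $d\le X^4$. There exist a positive integer $N_d$ with $\log N_d=O(\log^2X)$ and a box $W_d\subset N_d^{-1}R[i]$ with the following properties. All $w\in W_d$ satisfy $|w|=|w^\sigma|=1$. For every odd $q\le X^4$ coprime to $N_d$, a random $w\in W_d$ can be coupled with a uniformly distributed $(g_+,g_-,g)\in S^1\times S^1\times T(q)$ so that, with probability at least $1-1/X$,
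\[
|w-g_+|\le X^{-2},\qquad |w^\sigma-g_-|\le X^{-2},\qquad w\equiv g\pmod q .
\]
\end{prop}

\begin{proof}
Put $M=X^3$, $S=X^{20}$, $J=\lceil32\log_2X\rceil$. Choose $a_+,a_-$ uniformly and independently from $\{0,\dots,M-1\}$, and let $P_\pm=S^2\exp(\pi ia_\pm/M)$. Round $(P_++P_-)/2$ and $(P_+-P_-)/(2\sqrt d)$ to Gaussian integers. To each of the four real coordinates add an independent uniform element of $\{0,\dots,S-1\}$. Call the results $\alpha',\alpha''$, and put $\alpha=\alpha'+\alpha''\sqrt d$.

Both $|\alpha-P_+|$ and $|\alpha^\sigma-P_-|$ are $O(S\sqrt d)$. Hence $\alpha/\bar\alpha$ and $(\alpha/\bar\alpha)^\sigma$ lie within $O(X^{-18})$ of $\exp(2\pi ia_+/M)$ and $\exp(2\pi ia_-/M)$, respectively. Given $a_\pm$, the residue of $\alpha$ modulo $q$ is within $4q/S$ of uniform in total variation.

Take independent copies $\alpha_1,\dots,\alpha_J$. Let $W_d$ be generated by the vectors $\alpha_j/\bar\alpha_j$, and let $N_d=\prod_j|\alpha_j\alpha_j^\sigma|^2$. Then $N_dW_d\subset R[i]$ and $\log N_d=O(\log^2X)$.

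Fix an odd $q\le X^4$. The group $G=(\Z/M)^2\times T(q)$ has order at most $X^{22}$. If $q$ is coprime to $N_d$, each $\alpha_j$ determines an element $(a_+,a_-,\alpha_j/\bar\alpha_j)$ of $G$. Let $\nu$ be the distribution of a random subset sum of these $J$ elements. For independent uniform elements of $G$ we would have
\[
\mathbb E\sum_{\kappa\ne1}|\hat\nu(\kappa)|^2=(|G|-1)2^{-J}\le X^{-10},
\]
where $\kappa$ runs over the characters of $G$. If the sum is at most $X^{-2}$, then $\nu$ is within $1/X$ of uniform. Thus the probability that $q$ is coprime to $N_d$ and $\nu$ is farther than $1/X$ from uniform is at most $X^{-8}+4Jq/S$. These probabilities add up to less than $1$ over all $q\le X^4$. Fix a choice for which none of the events occurs. It remains to couple the uniform measures on $\Z/M$ and $S^1$. The total angular error is $O(X^{-3}+JX^{-18})$, which is less than $X^{-2}$.
\end{proof}

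\section{The case of the Gaussian field}\label{gauss}

Rotations from $\Q(i)$ give periodic sets, so they cannot cover the whole plane. We show that they can cover everything except small neighbourhoods of a very sparse set of rational points.

Choose a prime $p\equiv1\pmod4$ with $e^{\lambda^2}\le p\le2e^{\lambda^2}$, and write $p=\varpi\bar\varpi$ in $\OO$. The map $\psi(a)=\re(a/\varpi)$ is an isomorphism of the additive group of $\OO/\varpi\OO=\F_p$ onto $p^{-1}\Z/\Z$.

Every element of $\F_p^*$ other than $1$ is the residue of $(s+i)/(s-i)$ for some $0\le s<p$ with $p\nmid s^2+1$. Represent in this way the powers $h,h^2,h^4,\dots$ of a primitive root $h$, taking $\lceil\log_2p\rceil$ of them and representing the residue $1$ by the vector $1$. By binary expansion, the box generated by these vectors contains a complete set $V$ of representatives of $\F_p^*$. Thus there is a positive integer $D$ with
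\[
DV\subset\OO,\qquad p\nmid D,\qquad \log D=O(\lambda^4).
\]

For an integer $k$ with $k\ge\lambda^5$ and $\log k\le\lambda^{2/3}$ put
\[
L_k=\Big\lceil\frac{20k\log k}{\log p}\Big\rceil,\qquad\text{so that}\quad
|\varpi|^{L_k}\ge k^{10k},\quad L_k\le\frac{21k\log k}{\log p}.
\]

\begin{prop}\label{scale}
There is a set $A_k$ of $O(\eps^{-1}\lambda k\log k)$ unit vectors such that every $z$ not covered by $A_k$ satisfies
\begin{equation}\label{approx}
qz=\varpi^{L_k}b+e,\qquad q\in\Z,\quad 1\le q\le2k^{2k},\quad b\in\OO,\quad |e|\le k^{2k}.
\end{equation}
\end{prop}

\begin{proof}
Write $L=L_k$. The first $k$ primes $p_j\equiv1\pmod4$ are at most $k^2$. Factor $p_j=\beta_j\bar\beta_j$ in $\OO$, and let $U$ be the box generated by the vectors $\beta_j/\bar\beta_j$. It has $2^k$ distinct elements, each of the form $\alpha/\bar\alpha$ with $\alpha\in\OO$ and $|\alpha|^2\le k^{2k}$.

Fix $z$ and put $m=\lceil4/\eps\rceil$. For $u\in U$ let $g(u)$ be a Gaussian integer nearest to $muz$, so that $|uz-g(u)/m|\le\eps/4$. For uniform $u\in U$ consider the random variables
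\[
Y_j=g(u)\bmod mD\varpi^j,\qquad 0\le j\le L .
\]

Suppose first that $Y_L$ takes the same value at distinct $u=\alpha/\bar\alpha$ and $u_1=\alpha_1/\bar\alpha_1$. Then $(u-u_1)z$ is within distance $1$ of $\varpi^L\OO$. Since
\[
u-u_1=\frac{2i\im(\alpha\bar\alpha_1)}{\bar\alpha\bar\alpha_1},
\]
multiplication by $\pm i\bar\alpha\bar\alpha_1$ gives \eqref{approx} with $q=2|\im(\alpha\bar\alpha_1)|$.

Now suppose that $Y_L$ is injective on $U$. Its Shannon entropy is $H(Y_L)=k\log2$, whereas $H(Y_0)\le2\log(mD)=O(\lambda^4)$. By the chain rule,
\begin{equation}\label{entropy}
\frac1L\sum_{j=0}^{L-1}H(Y_{j+1}\mid Y_j)\ge\frac{k}{2L}\ge\frac{\log p}{42\log k}.
\end{equation}
Given $Y_j$, the variable $Y_{j+1}$ has at most $p$ values. Call a value \emph{light} if its conditional probability is at most $\eps^4$. There are at most $\eps^{-4}$ other values. So a conditional distribution whose light values have total mass $\mu$ has entropy at most $\log2+4\lambda+\mu\log p$. By \eqref{entropy}, the mean of $\mu$ over $j$ and $Y_j$ is at least
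\begin{equation}\label{light}
\frac1{42\log k}-\frac{4\lambda+1}{\lambda^2}\ge\frac1\lambda .
\end{equation}

Choose $j\in\{0,\dots,L-1\}$, $u\in U$ and $v\in V$ uniformly and independently, and put
\[
w=v\,(\bar\varpi/\varpi)^{j+1}u .
\]
Condition on $j$ and $Y_j$. Then $g(u)=g_0+mD\varpi^ja$ with fixed $g_0\in\OO$, and the value of $Y_{j+1}$ corresponds to the residue of $a$ modulo $\varpi$. We have
\[
\re\Big(v(\bar\varpi/\varpi)^{j+1}\frac{g(u)}m\Big)=\theta_v+\psi(b_va)\pmod 1,\qquad b_v=Dv\bar\varpi^{j+1},
\]
where $\theta_v$ does not depend on $a$. As $v$ runs over $V$, the residue of $b_v$ runs over $\F_p^*$.

Let $\nu$ be the conditional distribution of $a\in\F_p$ restricted to the light values, let $\mu$ be its mass, and put $\hat\nu(b)=\sum_a\nu(a)e^{2\pi i\psi(ba)}$. For an integer $t$ not divisible by $p$, Parseval's identity gives
\[
\mathbb E_v|\hat\nu(tb_v)|^2\le\frac p{p-1}\sum_a\nu(a)^2\le2\eps^4 .
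\]
Put $\delta=\eps/4$ and $f(x)=\max(0,1-\|x\|/\delta)$. The Fourier coefficients of $f$ are nonnegative and add up to $1$. Moreover, $\hat f(0)=\delta$ and $\hat f(t)\le1/(\pi^2\delta t^2)$. Treating the multiples of $p$ separately, we obtain
\[
\mathbb E_v\sum_a\nu(a)f\big(\theta_v+\psi(b_va)\big)\ge\delta\mu-\sqrt2\,\eps^2-\frac1{3\delta p^2}\ge\delta\mu-3\eps^2 .
\]
Average over $j$ and $Y_j$, and take into account \eqref{light} and the rounding error $\eps/4$. This yields
\[
\PP\big(\|\re(wz)\|\le\eps/2\big)\ge\frac{\eps}{4\lambda}-3\eps^2\ge\frac\eps{5\lambda}.
\]
The distribution of $w$ does not depend on $z$. Its values lie in $N^{-1}\OO$, where $N=Dp^Lp_1\cdots p_k$ and $\log N=O(k\log k)$. Proposition~\ref{sample}, with $w''=0$, gives a set $A_k$ covering all $z$ for which $Y_L$ is injective.
\end{proof}

The rational approximations obtained at different scales turn out to be the same.

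\begin{prop}\label{rational}
Let $K\ge\lambda^6$ and $\log(2K)\le\lambda^{2/3}$. There exist $\Pi\in\OO$ with $|\Pi|\ge e^K$ and a set $A$ of $O(\eps^{-1}\lambda^2K)$ unit vectors such that every $z$ not covered by $A$ has the form
\begin{equation}\label{form}
z=\xi+\gamma,\qquad |\xi|\le X,\qquad q\gamma\in\Pi\OO\quad\text{for some integer }1\le q\le X .
\end{equation}
\end{prop}

\begin{proof}
Put $k_0=\lceil\lambda^5\rceil$, and choose $k_1=2^sk_0$ in $[K,2K]$. Let $A$ be the union of the sets $A_k$ for $k=k_0,2k_0,\dots,k_1$. If $z$ is not covered, then \eqref{approx} holds at each of these scales. Denote the data at the scales $k$ and $2k$ by $(q,e)$ and $(q',e')$. Then
\[
q'e-qe'\in\varpi^{L_k}\OO,\qquad |q'e-qe'|\le4k^{2k}(2k)^{4k}<|\varpi|^{L_k}.
\]
Hence $e/q=e'/q'$. So the number $\xi=e/q$ is the same at all scales. Put $\gamma=z-\xi$.

The first scale gives $|\xi|\le X$ and $q\gamma\in\OO$ with $q\le2k_0^{2k_0}\le X$. At the last scale the integer multiplier is at most $2k_1^{2k_1}$, so its $\varpi$-adic valuation is at most $L_{k_1}/5$. Therefore $\gamma$ has valuation at least $4L_{k_1}/5$, and we may take $\Pi=\varpi^{\lceil L_{k_1}/2\rceil}$. Here $|\Pi|\ge k_1^{5k_1}\ge e^K$.
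\end{proof}

\section{Gluing rotated copies}\label{gluing}

If $0<|x|\le2$, then the equation $|x-\zeta|=1$ has a solution with $|\zeta|=1$. Thus $x$ is a sum of two unit vectors. Copies of $A$ rotated by such vectors let us remove any prescribed primes from the denominator of $\gamma$.

Let $n_0\ge2$ be an integer, and put $n=n_0^{M}$ with $M=\lceil2\log_2X\rceil+1$. Call $\gamma\in\Q(i)$ \emph{reduced} if $q\gamma\in n_0\OO$ for some positive integer $q\le X^2$ coprime to $n_0$.

\begin{prop}\label{glue}
Let $A$ and $\Pi$ be as in Proposition~\ref{rational}, with $|\Pi|>4nX^5$, and let $1\le\omega\le X^2$. There is a set $A(\omega)$ of at most $4|A|$ unit vectors such that, for every $z$ not covered by it,
\[
\omega z=\xi+\gamma,\qquad |\xi|\le4\omega X,\qquad \gamma\text{ is reduced}.
\]
\end{prop}

\begin{proof}
Put $m=\lceil\omega\rceil$, so that $m\le n$. Choose unit vectors with
\[
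\omega=m(\zeta_1+\zeta_2)=n(\zeta_3+\zeta_4),
\]
and let $A(\omega)=\bigcup_j\zeta_jA$. If $z$ is not covered, then each $\zeta_jz$ has a representation $\xi_j+\gamma_j$ as in \eqref{form}, with a multiplier $q_j$. The number
\[
\eta=m(\xi_1+\xi_2)-n(\xi_3+\xi_4)=n(\gamma_3+\gamma_4)-m(\gamma_1+\gamma_2)
\]
satisfies $q_1q_2q_3q_4\eta\in\Pi\OO$ and $|q_1q_2q_3q_4\eta|\le4nX^5$. Hence $\eta=0$, and
\[
\omega z=m(\xi_1+\xi_2)+n(\gamma_3+\gamma_4).
\]
The first term has modulus at most $4\omega X$. The second belongs to $\frac n{q_3q_4}\OO$. Every prime occurs in $q_3q_4\le X^2$ with exponent at most $M-1$, so the second term is reduced.
\end{proof}

\section{The case of biquadratic fields}

We cannot afford to include all primes up to $1/\eps$ in $n_0$. The remaining primes are a real obstacle for $\Q(i)$, since a line modulo $\ell$ may miss the unit circle. In a suitable field $\Q(i,\sqrt d)$ the obstacle disappears.

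We use Weil's bound in the following form \cite[Theorem~11.23]{IK}. If $F\in\F_\ell[s]$ has degree at most $8$ and is not a constant multiple of a square in $\overline\F_\ell[s]$, then the sum of the Legendre symbols of $F(s)$ over $s\in\F_\ell$ has modulus at most $7\sqrt\ell$.

For $c_0,c_1\in\OO$ define the linear forms
\[
c(w)=c_0w'+c_1w'',\qquad t(w)=\re c(w).
\]
Modulo $q$ they take values in $\OO/q\OO$ and $\Z/q$, respectively.

\begin{prop}\label{local}
Let $\ell$ be a sufficiently large prime not dividing $d(d+1)$, and let $c_0,c_1$ be not both in $\ell\OO$. Assume that $d$ is a quadratic non-residue modulo $\ell$, or that $c_0\in\ell\OO$. Then, for every $k\ge1$ and uniform $w\in T(\ell^k)$, the form $t(w)$ takes each value in $\Z/\ell^k$ with probability at least $1/(6\ell^k)$.
\end{prop}

\begin{proof}
Call $w\in T(\ell)$ \emph{regular} if the linear form $a\mapsto t(iaw)$ on $R/\ell R$ is nonzero. The reduction $T(\ell^{j+1})\to T(\ell^j)$ is onto, and its kernel consists of the elements $1+i\ell^ja$ with $a\in R/\ell R$. Multiplication of $w$ by such an element changes $t(w)$ by $\ell^jt(iaw)$. So above a regular point all $\ell^{k-1}$ lifts of the value of $t$ are equally likely. Since $|T(\ell)|\le(\ell+1)^2$, it suffices to find, for each $y\in\F_\ell$, at least $\ell/5$ regular points with $t(w)=y$.

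Fix $\tau,\iota\in\overline\F_\ell$ with $\tau^2=d$ and $\iota^2=-1$. Let $x_\pm$ be the image of $w$ under $\sqrt d\mapsto\pm\tau$, $i\mapsto\iota$. Under $i\mapsto-\iota$ the corresponding images are $1/x_\pm$. Therefore the images of $c(w)$ under $i\mapsto\iota$ and $i\mapsto-\iota$ are
\[
a_+x_++a_-x_-\qquad\text{and}\qquad b_+/x_++b_-/x_- ,
\]
where $a_\pm$ and $b_\pm$ are the corresponding images of $(c_0\pm c_1/\tau)/2$. If $\tau\notin\F_\ell$, or if $c_0\in\ell\OO$, both elements $c_0\pm c_1/\tau$ of $\overline\F_\ell\otimes\OO$ are nonzero. Thus
\begin{equation}\label{both}
(a_+,b_+)\ne(0,0),\qquad(a_-,b_-)\ne(0,0).
\end{equation}
The norm $Q(w)=c(w)\overline{c(w)}\in\F_\ell$ equals
\[
Q(w)=a_+b_++a_-b_-+a_+b_-\rho+a_-b_+\rho^{-1},\qquad\rho=x_+/x_- .
\]

\emph{Case 1: $a_+b_-\ne0$ or $a_-b_+\ne0$.} For all but at most four $s\in\F_\ell$ we have a point $w_s=(s+\sqrt d+i)/(s+\sqrt d-i)$ of $T(\ell)$, and for this point
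\[
\rho=\frac{(s+\tau+\iota)(s-\tau-\iota)}{(s+\tau-\iota)(s-\tau+\iota)} .
\]
The two zeros and the two poles are distinct, because $d\ne0,-1$ in $\F_\ell$. So $Q(w_s)-y^2$ is a rational function of $s$ over $\F_\ell$, of degree at most $4$, with a simple pole. Apply Weil's bound to the product of its numerator and denominator. For $\ell/2+O(\sqrt\ell)$ values of $s$ we obtain $Q(w_s)\ne0$ and $Q(w_s)-y^2=b^2$ with $b\in\F_\ell^*$.

For such $s$ the element $u=(y+ib)/c(w_s)$ of $\OO/\ell\OO$ has norm $1$. We have $t(uw_s)=y$ and $t(iuw_s)=-b\ne0$, so $uw_s$ is regular. Multiplication by $u$ does not change $\rho$, and each value of $\rho$ comes from at most two $s$. This gives at least $\ell/5$ distinct points.

\emph{Case 2: $a_+b_-=a_-b_+=0$.} By \eqref{both}, after replacing $\iota$ by $-\iota$ if necessary, $b_+=b_-=0$ and $a_+a_-\ne0$. Then both $c_0$ and $c_1$ vanish under $i\mapsto-\iota$. They are not both zero in $\OO/\ell\OO$, so this ring is not a field and $\iota\in\F_\ell$. The substitution $i\mapsto\iota$ identifies $T(\ell)$ with $(R/\ell R)^*$, and $t$ with the nonzero linear form $(a_+x_++a_-x_-)/2$ on $R/\ell R$. Every point is regular. As $a_+a_-\ne0$, the line $t=y$ contains at most two non-units, and hence at least $\ell-2$ points of $T(\ell)$.
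\end{proof}

For $\gamma\in\Q(i)$ let $q(\gamma)$ be the least positive integer $q$ with $q\gamma\in\OO$. If $q(\gamma)\le4/\eps$, let $\mathcal P(\gamma)$ be the set of all its prime divisors. Otherwise let $\mathcal P(\gamma)$ be a fixed inclusion-minimal set of prime divisors whose full powers in $q(\gamma)$ have product greater than $4/\eps$. If all these primes exceed $e^{\sqrt\lambda}$, then
\[
|\mathcal P(\gamma)|\le r:=\sqrt\lambda+2 .
\]

\begin{prop}\label{finish}
Let $d\le X^4$, $d\equiv2\pmod4$. Suppose that $n_0$ is divisible by $d(d+1)N_d$ and by every prime up to $e^{\sqrt\lambda}$. There is a set $B_d$ of $O(6^r\eps^{-1}\log^2X)$ unit vectors which covers every $z$ such that
\[
z=\xi_0+\gamma_0,\qquad\sqrt d\,z=\xi_1+\gamma_1,\qquad|\xi_0|\le4X,\qquad|\xi_1|\le4\sqrt d\,X,
\]
where $\gamma_0,\gamma_1$ are reduced and $d$ is a non-residue modulo each prime of $\mathcal P(\gamma_0)$.
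\end{prop}

\begin{proof}
Let $q$ be the least common multiple of $q(\gamma_0)$ and $q(\gamma_1)$, and put $c_j=q\gamma_j$. Then $q\le X^4$, the number $q$ is coprime to $n_0$, and $c_j\in n_0\OO$. Put $\xi_\pm=(\xi_0\pm\xi_1/\sqrt d)/2$, so that $|\xi_\pm|\le4X$. For $w\in W_d$,
\[
\re(wz)=\re(w\xi_++w^\sigma\xi_-)+t(w)/q .
\]
Here $t(w)$ is an integer, because $N_d$ divides $n_0$, and its residue modulo $q$ is determined by that of $w$. Put $\delta=\eps/4$, take $(g_+,g_-,g)$ from Proposition~\ref{box}, and let
\[
\Xi=\re(g_+\xi_++g_-\xi_-).
\]
We claim that
\begin{equation}\label{ideal}
\PP\big(\|\Xi+t(g)/q\|\le\delta\big)\ge6^{-r}\delta/2 .
\end{equation}

By the minimality of $q$, no prime $\ell\mid q$ divides both $c_0$ and $c_1$. If $\ell\nmid q(\gamma_0)$, then $c_0\in\ell\OO$. Thus Proposition~\ref{local} applies to each prime of $\mathcal P(\gamma_0)$ and to each prime divisor of $q$ not dividing $q(\gamma_0)$. Call these primes \emph{good}. If $q(\gamma_0)\le1/\delta$, all prime divisors of $q$ are good. Otherwise the full powers in $q$ of the primes of $\mathcal P(\gamma_0)$ have product greater than $1/\delta$. In both cases we can factor $q=q'q''$ into coprime parts so that $q'$ has at most $r$ prime divisors, all of them good, and
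\[
\text{either}\quad q'>1/\delta\qquad\text{or}\quad q'=q\le1/\delta .
\]
By the Chinese remainder theorem, $t(g)$ takes each value modulo $q'$ with probability at least $6^{-r}/q'$, independently of $g_\pm$ and of $g$ modulo $q''$.

Let $q'>1/\delta$. Given $g_\pm$ and $g$ modulo $q''$, the possible values of $\Xi+t(g)/q$ form a coset of $\frac1{q'}\Z/\Z$. At least $\delta q'$ of them lie within $\delta$ of zero, and \eqref{ideal} follows.

Let $q'=q\le1/\delta$. The probability in \eqref{ideal} is at least $6^{-r}q^{-1}\PP(\|q\Xi\|\le q\delta)$. Given $g_-/g_+$, we have $q\Xi=a\cos\varphi$ with constant $a\ge0$ and uniform $\varphi$. If $a>0$, this variable has density at least $1/(\pi a)$ on $(-a,a)$. The points with $\|x\|\le q\delta$ occupy at least the fraction $q\delta$ of this interval. So $\PP(\|q\Xi\|\le q\delta)\ge q\delta/2$, which is also true for $a=0$. This proves \eqref{ideal}.

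Under the coupling, $\re(wz)$ differs from $\Xi+t(g)/q$ modulo $1$ by at most $8/X\le\eps/4$, except with probability $1/X$. Hence
\[
\PP\big(\|\re(wz)\|\le\eps/2\big)\ge6^{-r}\eps/8-1/X\ge6^{-r}\eps/10 .
\]
Since $|w|=|w^\sigma|=1$, we have $|w'|,|w''|\le1$. It remains to apply Proposition~\ref{sample} with $N=N_d$.
\end{proof}

\section{Construction of the covering}

We first choose the fields. Let $\mathcal P$ be a set of at most $r$ primes exceeding $e^{\sqrt\lambda}$, with product at most $X^2$. Take $d=4a+2$ with $a$ uniform in $\{0,\dots,X^3-1\}$. This number is a non-residue modulo every prime of $\mathcal P$ with probability at least $(2/5)^r-1/X\ge3^{-r}$. There are at most $X^2$ possible sets $\mathcal P$. Independent sampling therefore gives a set $\mathcal D$ of positive integers $d\le X^4$, $d\equiv2\pmod4$, with
\[
|\mathcal D|\le\lceil3^{r+1}\log X\rceil=\exp\big(O(\sqrt\lambda)\big),
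\]
which contains a suitable $d$ for every such $\mathcal P$.

Next put
\[
n_0=\prod_{\substack{\ell\le e^{\sqrt\lambda}\\ \ell\text{ prime}}}\ell\ \cdot\prod_{d\in\mathcal D}d(d+1)N_d ,
\]
and define $n$ as in Section~\ref{gluing}. Then $\log n_0=O(e^{\sqrt\lambda}+|\mathcal D|\log^2X)$, and so
\[
K:=\log(5nX^5)=\exp\big(O(\sqrt\lambda)\big).
\]
This value is admissible in Proposition~\ref{rational} and gives $|\Pi|>4nX^5$. Note that the bound $X$ in that proposition does not depend on $K$, so the choice of parameters is not circular.

The covering set is
\[
\mathcal A=A(1)\cup\bigcup_{d\in\mathcal D}\big(A(\sqrt d)\cup B_d\big).
\]
Its size is at most
\[
O\Big(|\mathcal D|\,\eps^{-1}\big(\lambda^2K+6^r\log^2X\big)\Big)=\eps^{-1}\exp\big(O(\sqrt\lambda)\big).
\]

Suppose that some $z$ is not covered by $\mathcal A$. Proposition~\ref{glue} with $\omega=1$ gives $z=\xi_0+\gamma_0$ with $|\xi_0|\le4X$ and $\gamma_0$ reduced. The number $q(\gamma_0)$ is at most $X^2$, and its prime divisors exceed $e^{\sqrt\lambda}$. Hence some $d\in\mathcal D$ is a non-residue modulo each prime of $\mathcal P(\gamma_0)$. Proposition~\ref{glue} with $\omega=\sqrt d$ gives the required representation of $\sqrt d\,z$. By Proposition~\ref{finish}, the point $z$ is covered by $B_d$, a contradiction.

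This settles all sufficiently small $\eps$. The other values follow because $N(\eps)$ is non-increasing. We have proved the following estimates.

\begin{thm}\label{main}
There is an absolute constant $C$ such that, for all $0<\eps<1/2$,
\[
\frac1{2\eps}\le N(\eps)\le\frac1\eps\exp\Big(C\sqrt{\log(1/\eps)}\Big).
\]
\end{thm}

\begin{cor}
Polynomially many rotations of the pyjama set cover the plane. More precisely,
\[
\lim_{\eps\to0}\frac{\log N(\eps)}{\log(1/\eps)}=1 .
\]
\end{cor}

\begin{rmk}
Let $\Gamma$ be the additive group generated by $\mathcal A$, that is, the union of all Minkowski sums of copies of $\pm\mathcal A$. The homomorphisms $x\mapsto\re(xz)\bmod1$ separate the points of $\Gamma$, so they form a dense subgroup of its dual group. Consequently every homomorphism $\Gamma\to\mathbb R/\Z$, continuous or not, maps some vector of $\mathcal A$ to within $\eps$ of zero.
\end{rmk}

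\section{Conclusion}

Boxes of unit vectors with many generators, together with a few rotated copies, determine the pyjama number up to a factor $\eps^{-o(1)}$. The construction uses random choices, and we have not tried to make the constant $C$ small.

The remaining factor comes from a balance between two costs. Removing all primes up to $y$ by gluing costs a factor of about $y$. The larger primes are handled by the biquadratic fields, at a constant cost for each of at most about $\log(1/\eps)/\log y$ primes. The choice $\log y=\sqrt{\log(1/\eps)}$ makes the logarithms of the two costs comparable. We do not know whether $\eps N(\eps)$ is bounded by a power of $\log(1/\eps)$, or whether it tends to infinity.

\end{document}
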